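\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dual}{^{\vee}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}

\title[The toral rank conjecture in rank four]{The toral rank conjecture in rank four\\ via cosections of rank two bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Halperin's toral rank conjecture for tori of rank four: a finite complex with an almost free action of $(S^1)^4$ has total Betti number at least $16$. We deduce it from a sharp lower bound for the rank of a flagged two-periodic complex over a four dimensional regular local ring. That bound is the $\ZZ/2$-graded case of the rank conjecture of Avramov-Buchweitz-Iyengar for these rings, and holds in every characteristic.
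\end{abstract}

\maketitle

\section{Introduction}

In this paper, we prove the toral rank conjecture in rank four, by studying sections and cosections of the kernel bundles of a two-periodic complex.

An action of the torus $T=(S^1)^r$ is called almost free if all of its isotropy groups are finite. In \cite{Ha}, Halperin conjectured that a non-empty finite $T$-CW complex $X$ on which $T$ acts almost freely satisfies
\begin{equation}\label{TRC}
\dim_\QQ H^*(X;\QQ)\ge 2^r .
\end{equation}
Equality holds for $T$ acting on itself.

The lower bound $2r$, and the bound $2(r+1)$ for $r\ge 3$, are due to Allday and Puppe (\cite{AP1,AP2}; see also \cite{Pu}). They give \eqref{TRC} for $r\le 3$. Amann (\cite{Am}) improved the bound to $2(r+\lfloor r/3\rfloor)$. For $r=4$ these estimates give $10$. Stronger estimates are available when more is assumed on the space or on the action, for instance in the works of Zoller (\cite{Zo}) and of Amann-Zoller (\cite{AZ}). To our knowledge, $r=4$ was the first open case of \eqref{TRC}.

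\begin{theo}\label{main-top}
Let a torus $T$ of rank at least four act almost freely on a non-empty finite $T$-CW complex $X$. Then $\dim_\QQ H^*(X;\QQ)\ge 16$. In particular, the toral rank conjecture holds for $r=4$.
\end{theo}

This covers smooth almost free actions on compact manifolds. The theorem is a consequence of a statement in commutative algebra. A \emph{two-periodic complex} over a ring $R$ is a sum $F=F^+\oplus F^-$ of two free modules of finite rank, with an $R$-linear map $D$ such that $D(F^\pm)\subset F^\mp$ and $D^2=0$. Its homology is $H(F)=\ker D/\im D=H^+(F)\oplus H^-(F)$. We call $F$ \emph{flagged} if $D$ is strictly upper triangular in some ordered basis consisting of elements of $F^+\cup F^-$.

Following a problem of Carlsson (\cite{Ca}), Avramov, Buchweitz and Iyengar (\cite{ABI}) studied strictly triangular square-zero matrices, with no grading imposed. They conjectured that over a local ring of dimension $d$, such a matrix has size at least $2^d$ if its homology is non-zero and of finite length, and they proved this for regular rings with $d\le 3$. For free resolutions over regular local rings of residue characteristic different from two, the bound is a theorem of Walker (\cite{Wa}). For longer complexes it fails when $d\ge 8$, by the examples of Iyengar and Walker (\cite{IW}). We prove it for two-periodic complexes in dimension four.

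\begin{theo}\label{main-alg}
Let $R$ be a regular local ring of dimension four or, more generally, a four dimensional Gorenstein local ring that is a unique factorization domain. Let $F$ be a flagged two-periodic complex over $R$ whose homology is non-zero and of finite length. Then $\rank F\ge 16$.
\end{theo}

No hypothesis is made on the characteristic, and $D$ may have unit entries. The Koszul complex shows that the bound is sharp. Without the flag the statement is false (see \S\ref{example}). Our argument uses the $\ZZ/2$-grading throughout, and it does not decide the ungraded form of the conjecture of \cite{ABI}. Nor does it give \eqref{TRC} for $r\ge 5$.

Here is the idea of the proof. On the punctured spectrum $U$ of $R$, the kernels of $D$ form two vector bundles $K^+$ and $K^-$, whose ranks add up to half the rank of $F$. The intermediate cohomology of either bundle recovers $H(F)$. The two ends of the flag split off trivial summands from these bundles, so that if $\rank F<16$, a summand of rank two has to carry all of $H(F)$. Now triangularity supplies sections that involve few coordinates, and cosections that kill most generators. A rank two bundle with a non-zero cosection whose image needs only two generators has no intermediate cohomology. This forces certain steps of the flag to be large, and adding up their ranks gives $16$.

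The passage from complexes to bundles on $U$ goes back to Horrocks (\cite{Ho}). The fact on rank two bundles just used is a local form of the classical observation, from Serre's correspondence, that a bundle with a section vanishing on a complete intersection splits (cf.\ \cite[Ch.~I, \S5]{OSS}). Cutting a triangular matrix into levels and counting ranks is the method behind the linear bounds in \cite{AP2,ABI}.

The sections are arranged in the following order. In \S2, we collect the facts on bundles over $U$ that we need. The kernel bundles and their summands are constructed in \S3. Theorem \ref{main-alg} is proved in \S4, and Theorem \ref{main-top} in \S5.

\section{Bundles on the punctured spectrum}

In \S\S2--4, we fix a Gorenstein local unique factorization domain $(R,\fm)$ of dimension four. We write $U=\spec R-\{\fm\}$ and $\sO=\sO_U$, and we abbreviate $H^i(U,E)$ to $H^i(E)$. As $R$ has depth four,
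\begin{equation}\label{depth}
H^0(\sO)=R\quad\text{and}\quad H^1(\sO)=H^2(\sO)=0 .
\end{equation}
A bundle is a locally free sheaf of finite rank on $U$, and a subbundle is a subsheaf with locally free quotient. A free $R$-module and the trivial bundle it defines are denoted by the same letter.

\subsection{Intermediate cohomology}

For a bundle $E$, we set
$$h(E)=\length H^1(E)+\length H^2(E).$$
By \eqref{depth}, adding a trivial summand to $E$ does not change $h(E)$.

\begin{lemm}\label{basic}
Let $E$ be a bundle.
\begin{enumerate}
\item Every reflexive sheaf of rank one on $U$ is trivial. Hence $h(E)=0$ if $\rank E\le 1$.
\item The modules $H^1(E\dual)$ and $H^2(E)$ have the same finite length. Hence $h(E\dual)=h(E)<\infty$.
\item If $\rank E=2$ and $H^1(E)=0$, then $h(E)=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
A reflexive sheaf of rank one on $U$ is the restriction of a reflexive $R$-module of rank one. Such a module is free since $R$ is factorial. This gives (1).

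For (2), choose a finitely generated $R$-module $M$ that restricts to $E$, and a resolution $P_\bullet\to M$ by finite free modules. On $U$ the sequence
$$0\lra E\dual\lra P_0\dual\lra P_1\dual\lra P_2\dual$$
is exact. Thus the global sections of $P_0\dual/E\dual$ form the module $\ker(P_1\dual\to P_2\dual)$, and \eqref{depth} gives $H^1(E\dual)\cong\Ext^1_R(M,R)$. This module has finite length, because $M$ is locally free on $U$. By local duality over the Gorenstein ring $R$ (\cite[\S3.5]{BH}), its Matlis dual is $H^3_\fm(M)\cong H^2(E)$.

If $\rank E=2$, then $\det E$ is trivial by (1), and so $E\dual\cong E$. Therefore (3) follows from (2).
\end{proof}

\subsection{Cosections of rank two bundles}

By a cosection of $E$ we mean a homomorphism $E\to\sO$.

\begin{lemm}\label{cosection}
Let $E$ be a bundle of rank two, and let $\sigma$ be a non-zero cosection of $E$. If the ideal sheaf $\sigma(E)$ is generated by at most two elements of $R$, then $h(E)=0$.
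\end{lemm}

\begin{proof}
Put $\sI=\sigma(E)$. If $\sI$ is generated by one element, then $\sI\cong\sO$. Otherwise it is generated by two non-zero elements. Dividing them by their greatest common divisor, we get $\sI\cong(x,y)\sO$ with $x$ and $y$ coprime, and hence an exact sequence
$$0\lra\sO\lra\sO^{2}\lra\sI\lra 0 .$$
In both cases $H^1(\sI)=0$ by \eqref{depth}. The kernel of $\sigma$ is reflexive of rank one, so it is trivial. It follows that $H^1(E)=0$, and we conclude by Lemma \ref{basic}(3).
\end{proof}

We will apply the two lemmas in the following form.

\begin{prop}\label{count}
Let $E$ be a bundle with $h(E)>0$, and let $V=V'\oplus V''$ be a sum of two free $R$-modules of finite rank. Then $\rank E\ge 2$, and the following hold.
\begin{enumerate}
\item If $E$ is a subbundle or a quotient of $V$, then $\rank V\ge 4$.
\item Suppose that $\rank E=2$ and that $q:V\to E$ is surjective. If some non-zero cosection of $E$ vanishes on $q(V'')$, then $\rank V'\ge 3$.
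\item Suppose that $\rank E=2$ and that $E$ is a subbundle of $V$. If some non-zero section of $E$ lies in $V'$, then $\rank V'\ge 3$.
\end{enumerate}
\end{prop}

\begin{proof}
The bound $\rank E\ge2$ is Lemma \ref{basic}(1).

For (1), by Lemma \ref{basic}(2) we may assume that $E$ is a quotient of $V$. Suppose $\rank V\le 3$. Since $E$ is not trivial and has rank at least two, the ranks of $V$ and $E$ are three and two. The kernel of $V\to E$ is then trivial of rank one, and \eqref{depth} gives $H^1(E)=0$. This contradicts Lemma \ref{basic}(3).

In (2), the image of the cosection $\sigma$ is generated by the values of $\sigma\circ q$ on a basis of $V'$. So (2) follows from Lemma \ref{cosection}.

For (3), apply (2) to the surjection $V\dual\to E\dual$, viewing the given section of $E$ as a cosection of $E\dual$.
\end{proof}

\section{Flagged two-periodic complexes}

\begin{defi}
A two-periodic complex over $R$ is admissible if it is flagged and its homology is non-zero and of finite length.
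\end{defi}

Note that $D\ne0$ for an admissible complex.

\subsection{Reduced flags}

We first group the basis into levels of alternating parity.

\begin{lemm}\label{flag}
Let $F$ be admissible. After exchanging $F^+$ and $F^-$ if necessary, there is a decomposition $F=L_0\oplus\cdots\oplus L_\ell$ into non-zero free modules, with $\ell\ge 1$, such that
\begin{enumerate}
\item $L_i\subset F^+$ for $i$ even, and $L_i\subset F^-$ for $i$ odd;
\item $D(L_i)\subset L_{i-1}\oplus L_{i-3}\oplus\cdots$;
\item the component $d_i:L_i\to L_{i-1}$ of $D$ is non-zero for $1\le i\le\ell$.
\end{enumerate}
\end{lemm}

\begin{proof}
Take an ordered homogeneous basis in which $D$ is strictly upper triangular, and divide it into maximal runs of consecutive elements of equal parity. Choose the basis so that the number $\ell+1$ of runs is least, and let $L_0,\dots,L_\ell$ be the spans of the runs. After exchanging the parities if necessary, (1) and (2) hold. Since $D\ne 0$, we have $\ell\ge1$, and (3) holds if $\ell=1$.

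Suppose $\ell\ge2$ and $d_i=0$. Then $D$ remains strictly upper triangular when the run of $L_i$ is moved in front of that of $L_{i-1}$. The run of $L_i$ now joins that of $L_{i-2}$ if $i\ge 2$, and the run of $L_{i-1}$ joins that of $L_{i+1}$ if $i<\ell$. At least one of the two happens, which contradicts the choice of the basis.
\end{proof}

We call a decomposition satisfying (1)--(3) a \emph{reduced flag} of length $\ell$. We write $n_i=\rank L_i$ and $\rho_i=\rank d_i$, where ranks are taken over the fraction field of $R$. The component $L_{i+1}\to L_{i-1}$ of $D^2$ is $d_id_{i+1}$. Hence
\begin{equation}\label{levels}
d_id_{i+1}=0\quad\text{and}\quad n_i\ge\rho_i+\rho_{i+1}\ge 2\qquad\text{for } 0<i<\ell .
\end{equation}

\subsection{The kernel bundles}

We denote by $K^\pm$ the kernel of the homomorphism $D:F^\pm\to F^\mp$ of sheaves on $U$.

\begin{lemm}\label{kernel}
Let $F$ be a flagged two-periodic complex with homology of finite length. Then $K^\pm$ is a subbundle of $F^\pm$, the sequences
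\begin{equation}\label{ses}
0\lra K^\pm\lra F^\pm\overset{D}{\lra}K^\mp\lra 0
\end{equation}
are exact, and $h(K^+)=h(K^-)=\length H(F)$.
\end{lemm}

\begin{proof}
The homology vanishes on $U$, so \eqref{ses} is exact. Let us work over the local ring of a point of $U$, with a basis $e_1,e_2,\dots$ in which $D$ is strictly upper triangular. We define an endomorphism $s$ with $Ds+sD=1$ by induction on the basis. Suppose $s$ is defined, and the identity holds, on the span of $e_1,\dots,e_{j-1}$. This span contains $De_j$, so $e_j-sDe_j$ is a cycle. It is therefore a boundary, and we choose $se_j$ with $Dse_j=e_j-sDe_j$. The map $Ds$ is then a projection onto $\ker D$. Thus $K^\pm$ is locally a direct summand of $F^\pm$.

By \eqref{depth}, $H^0(K^\pm)$ is the module of cycles in $F^\pm$. The cohomology sequences of \eqref{ses} now give
$$H^\pm(F)\cong H^1(K^\mp)\cong H^2(K^\pm),$$
and the last assertion follows.
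\end{proof}

In particular $F^+$ and $F^-$ have the same rank. We denote it by $n$. For an admissible complex with a reduced flag,
\begin{equation}\label{n}
n=\rank K^++\rank K^-=n_0+n_2+n_4+\cdots=n_1+n_3+n_5+\cdots .
\end{equation}

\subsection{Splitting off the ends of the flag}

Let $F$ be admissible, with a reduced flag of length $\ell$. We introduce the sheaves
$$A=K^+\cap(L_2\oplus L_4\oplus\cdots)\quad\text{and}\quad B=D(L_{\ell-2}\oplus L_{\ell-4}\oplus\cdots)$$
on $U$. We let $\bar D:F^-\to L_2\oplus L_4\oplus\cdots$ be $D$ followed by the projection with kernel $L_0$. Thus $\bar D$ vanishes on $L_1$ and equals $d_3$ on $L_3$.

\begin{lemm}\label{split}
With this notation, the following hold.
\begin{enumerate}
\item $K^+=L_0\oplus A$, and $A=\bar D(L_3\oplus L_5\oplus\cdots)$.
\item $D$ is injective on $L_\ell$. We have $K^-=B\oplus D(L_\ell)$ for $\ell$ even, and $K^+=B\oplus D(L_\ell)$ for $\ell$ odd.
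\item Suppose that $\ell\ge 3$ is odd and $\rho_1=n_0$. Put $C=A\cap B$. Then $B=L_0\oplus C$, and $C=\bar D(L_3\oplus L_5\oplus\cdots\oplus L_{\ell-2})$.
\end{enumerate}
The sheaves $A$ and $B$, and $C$ in case $(3)$, are subbundles of $F$ with $h>0$.
\end{lemm}

\begin{proof}
Part (1) holds because $L_0\subset K^+=D(F^-)$.

For (2), put $F'=L_{\ell-2}\oplus L_{\ell-4}\oplus\cdots$. The kernel $K$ of $D$ on $F'\oplus L_\ell$ lies in the image of $D$. As $D$ has no component with values in $L_\ell$, we have $K\subset F'$. So by \eqref{ses}, $D$ maps $(F'/K)\oplus L_\ell$ isomorphically onto the other kernel bundle.

For (3), consider the homomorphism $L_0\to K^+/B\cong L_\ell$. It vanishes on $d_1(L_1)=D(L_1)\subset B$, which has the same rank as $L_0$. It is therefore zero, that is, $L_0\subset B$. Now (1) gives $B=L_0\oplus(A\cap B)$, and $C$ is the image of $B$ under the projection with kernel $L_0$.

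Each of the three sheaves is a direct summand of $K^+$ or $K^-$ with trivial complement. Hence the last assertion follows from Lemma \ref{kernel}.
\end{proof}

We will use without comment that a subbundle of $F$ contained in one $L_i$ is a subbundle of that $L_i$. For flags of even length, duality exchanges the ranks of $A$ and $B$.

\begin{lemm}\label{duality}
Suppose $\ell$ is even. Then the dual complex $F\dual$ is admissible, and $L_\ell\dual,\dots,L_0\dual$ is a reduced flag of it. The bundle $A$ of this flag has the same rank as the bundle $B$ of $F$.
\end{lemm}

\begin{proof}
Conditions (1)--(3) of Lemma \ref{flag} are preserved when we transpose $D$ and reverse the order. The sequences \eqref{ses} stay exact after dualizing. So $F\dual$ is exact on $U$, its homology has finite length, and its even kernel bundle is $(K^-)\dual$. By Lemmas \ref{basic}(2) and \ref{kernel}, $H(F\dual)$ has length $h(K^-)>0$. The bundle $A$ of $F\dual$ has rank $\rank K^--n_\ell$, which is $\rank B$ by Lemma \ref{split}(2).
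\end{proof}

\section{The rank estimate}

Throughout this section, $F$ is an admissible complex with a reduced flag of length $\ell$. Since $\rank F=2n$, Theorem \ref{main-alg} amounts to the following.

\begin{prop}\label{eight}
We have $n\ge 8$.
\end{prop}

We treat the possible lengths in turn.

\subsection{Short flags}

\begin{lemm}\label{short}
If $\ell\le4$, then $n\ge 8$.
\end{lemm}

\begin{proof}
The bundle $A$ is non-zero. So by Lemma \ref{split}(1), we have $\ell\ge3$ and $A$ is a quotient of $L_3$. Proposition \ref{count}(1) gives $n_3\ge4$.

The sheaf $D(L_0\oplus L_2)$ lies in $L_1$. It equals $K^-$ if $\ell=3$, and $B$ if $\ell=4$. In either case it is a subbundle of $L_1$ with $h>0$, so that $n_1\ge 4$. Hence $n=n_1+n_3\ge8$.
\end{proof}

\subsection{Flags of length five and six}

Suppose $\ell\in\{5,6\}$, so that $F^-=L_1\oplus L_3\oplus L_5$. Since $d_5\neq 0$, there is a linear form $\varphi$ on $L_4$ with $\varphi\circ d_5\ne0$. Composing $\varphi$ with the projection $A\to L_4$, we obtain a cosection
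$$\sigma:A\lra\sO .$$
It is non-zero on $\bar D(L_5)$, and it vanishes on $A\cap L_2$.

On $L_2$ the map $D$ equals $d_2$. Therefore every element of $\ker d_2$ is a section of $A$ that is killed by $\sigma$, and $\rank(\ker d_2)\le\rank A-1$. Together with \eqref{levels}, this gives
\begin{equation}\label{n1}
n_1\ge 1+\rho_2\ge n_2+2-\rank A .
\end{equation}

\begin{lemm}\label{rank2}
If $\ell\in\{5,6\}$ and $\rank A=2$, then $n\ge8$.
\end{lemm}

\begin{proof}
The map $\bar D:F^-\to A$ is surjective, and $\sigma$ vanishes on $\bar D(L_1\oplus L_3)\subset A\cap L_2$. So $n_5\ge3$ by Proposition \ref{count}(2).

The module $\ker d_2$ contains $\im d_3\ne0$. Thus $A$ has a non-zero section lying in $L_2$, and $n_2\ge3$ by Proposition \ref{count}(3). By \eqref{n1}, $n_1\ge3$. Finally $n_3\ge2$ by \eqref{levels}, and $n=n_1+n_3+n_5\ge 8$.
\end{proof}

\begin{lemm}\label{six}
If $\ell=6$, then $n\ge8$.
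\end{lemm}

\begin{proof}
Suppose $n\le7$. By \eqref{n} and Lemma \ref{split},
$$\rank A+\rank B=n-n_0-n_6\le5 .$$
Both ranks are at least two, so one of them equals two. By Lemma \ref{duality}, after replacing $F$ by $F\dual$ we may assume that $\rank A=2$. This contradicts Lemma \ref{rank2}.
\end{proof}

\begin{lemm}\label{five}
If $\ell=5$, then $n\ge8$.
\end{lemm}

\begin{proof}
When $\rho_1=n_0$, the bundle $C$ of Lemma \ref{split}(3) equals $d_3(L_3)$. It is both a quotient of $L_3$ and a subbundle of $L_2$. By Proposition \ref{count}(1),
\begin{equation}\label{middle}
\rho_1=n_0\quad\Longrightarrow\quad n_2\ge4\ \text{ and }\ n_3\ge4 .
\end{equation}

Suppose $n\le7$. Lemma \ref{rank2} gives $\rank A\ge3$. As $h(K^-)>0$, we get
$$2\le\rank K^-=n-n_0-\rank A\le3 .$$

Assume first that $\rank K^-=3$. Then $n_0=1$ and $\rank A=3$. Since $d_1\ne0$, we have $\rho_1=n_0$, and \eqref{middle} applies. By \eqref{n1}, $n_1\ge3$. Hence $n=n_1+n_3+n_5\ge3+4+1$, a contradiction.

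Assume next that $\rank K^-=2$. Choose a linear form $\psi$ on $L_3$ with $\psi\circ d_4\ne0$, and let $\tau:K^-\to\sO$ be its composite with the projection to $L_3$. The cosection $\tau$ is non-zero on $D(L_4)$, and vanishes on $K^-\cap L_1$, which contains $D(L_0\oplus L_2)$. Applying Proposition \ref{count}(2) to $D:F^+\to K^-$, we obtain $n_4\ge3$.

The module $\ker d_1$ contains $\im d_2\ne0$. Its elements are sections of $K^-$ that lie in $L_1$ and are killed by $\tau$. So $\ker d_1$ has rank one, and $n_1\ge3$ by Proposition \ref{count}(3). It follows that
$$n_0\ge\rho_1=n_1-1\ge2 .$$
Since $n_2\ge2$, $n_4\ge 3$ and $n_0+n_2+n_4\le7$, we must have $n_0=\rho_1=2$ and $n_2=2$. This contradicts \eqref{middle}.
\end{proof}

\subsection{Long flags}

\begin{lemm}\label{long}
If $\ell\ge7$, then $n\ge8$.
\end{lemm}

\begin{proof}
For $\ell\ge8$, we have $n\ge n_1+n_3+n_5+n_7\ge8$ by \eqref{levels}. Let $\ell=7$, and suppose $n\le7$. From $n=n_0+n_2+n_4+n_6$ and \eqref{levels}, we get $n_0=1$ and $n_2=2$. In particular $\rho_1=n_0$, so the bundle $C$ of Lemma \ref{split}(3) is defined.

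The map $D:L_2\oplus L_4\oplus L_6\to L_1\oplus L_3\oplus L_5$ is block triangular, with the non-zero diagonal blocks $d_2$, $d_4$ and $d_6$. Hence $\rank K^-\ge3$, and
$$\rank C=n-\rank K^--n_0-n_7\le2 .$$
As $h(C)>0$, the rank of $C$ is two. But $C$ contains $\bar D(L_3)=d_3(L_3)$, so it has a non-zero section lying in $L_2$. Proposition \ref{count}(3) gives $n_2\ge3$, a contradiction.
\end{proof}

Lemmas \ref{short}, \ref{six}, \ref{five} and \ref{long} cover all values of $\ell$. They establish Proposition \ref{eight}, and with it Theorem \ref{main-alg}.

\section{Applications and sharpness}

\subsection{Almost free torus actions}

Let $T$ be a torus of rank $r$. We write $S=H^*(BT;\QQ)=\QQ[t_1,\dots,t_r]$, with $\deg t_i=2$, and $S_+=(t_1,\dots,t_r)$. We use two standard facts on a finite $T$-CW complex $X$ (see \cite{AP2}, and also \cite{Pu}).
\begin{enumerate}
\item[(a)] (The minimal Hirsch-Brown model.) The graded module $G=S\otimes_\QQ H^*(X;\QQ)$ carries an $S$-linear differential $D$ of degree one such that $D(G)\subset S_+G$, and such that the homology of $G$ is isomorphic to the equivariant cohomology $H^*_T(X;\QQ)$.
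\item[(b)] If the action is almost free, then $H^*_T(X;\QQ)\cong H^*(X/T;\QQ)$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main-top}]
Let $G$ be as in (a). Since $S$ lies in even degrees, the parity of the degree makes $G$ a two-periodic complex over $S$. Choose a homogeneous basis of $H^*(X;\QQ)$, ordered by increasing degree. For a basis element $e$ of degree $m$, the element $De$ has degree $m+1$ and coefficients of degree at least two. So it involves only basis elements of degree at most $m-1$, and $G$ is flagged.

By (b), $H(G)$ is a non-zero graded $S$-module of finite dimension over $\QQ$. It is killed by a power of $S_+$, so its support is the single point $S_+$, which has codimension $r\ge4$. By Corollary \ref{height} below,
$$\dim_\QQ H^*(X;\QQ)=\rank_SG\ge16 . \qedhere$$
\end{proof}

The statement needed in the last step is the following global form of Theorem \ref{main-alg}.

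\begin{coro}\label{height}
Let $S$ be a regular Noetherian ring, and let $G$ be a flagged two-periodic complex over $S$. If the support of $H(G)$ has an irreducible component of codimension at least four, then $\rank G\ge16$.
\end{coro}

\begin{proof}
Localizing at the generic point of that component, we may assume that $(S,\mathfrak n)$ is regular local of dimension $d\ge4$, and that $H(G)$ is non-zero and of finite length. For $d=4$ we apply Theorem \ref{main-alg}. For $d>4$, choose $x\in\mathfrak n-\mathfrak n^2$. The homology sequence of
$$0\lra G\overset{x}{\lra}G\lra G/xG\lra0$$
shows that $H(G/xG)$ has finite length and contains $H(G)/xH(G)$, which is non-zero by Nakayama's lemma. As $G/xG$ is flagged over the regular local ring $S/xS$, we finish by induction on $d$.
\end{proof}

\subsection{The role of the flag}\label{example}

We close with a two-periodic complex of rank $8$ that satisfies all hypotheses of Theorem \ref{main-alg} except the flag. It is a Koszul complex built from a section and a cosection with zero composite, of the kind used in \cite{PV}. The entries come from the classical quadratic map from $\mathbb P^3$ to a four dimensional quadric.

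Let $R$ be regular local with $\fm=(x_1,x_2,x_3,x_4)$ and $\dim R=4$. Put
$$a=(x_1^2,\ x_2^2,\ x_1x_4+x_2x_3)\quad\text{and}\quad b=(x_4^2,\ -x_3^2,\ x_2x_3-x_1x_4).$$
On $F=\wedge^\bullet R^3$, graded by parity, let $\iota_i$ and $\epsilon_i$ be the contraction and the wedge operators of the standard basis, and define
$$D=\sum_{i=1}^3(a_i\iota_i+b_i\epsilon_i).$$
Then $D^2=\sum a_ib_i=0$. We also have $D\epsilon_i+\epsilon_iD=a_i$ and $D\iota_i+\iota_iD=b_i$. So $H(F)$ is killed by $x_1^2,\dots,x_4^2$, and has finite length.

If $H(F)$ were zero, then $\im D$ would be a syzygy of every order, and hence free. Then $\ker D=\im D$ would be a direct summand of $F$ contained in $\fm F$. It would vanish, which is absurd. Thus $H(F)\ne0$, although $\rank F=8$.

\begin{thebibliography}{OSS}

\bibitem[AP1]{AP1} C. Allday and V. Puppe, \emph{Bounds on the torus rank}, Transformation groups, Pozna\'n 1985, Lecture Notes in Math. 1217, Springer, 1986, 1--10.

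\bibitem[AP2]{AP2} C. Allday and V. Puppe, \emph{Cohomological methods in transformation groups}, Cambridge Stud. Adv. Math. 32, Cambridge Univ. Press, 1993.

\bibitem[Am]{Am} M. Amann, \emph{Cohomological consequences of (almost) free torus actions}, arXiv:1204.6276.

\bibitem[AZ]{AZ} M. Amann and L. Zoller, \emph{The toral rank conjecture and variants of equivariant formality}, J. Math. Pures Appl. 173 (2023), 43--95.

\bibitem[ABI]{ABI} L. Avramov, R.-O. Buchweitz and S. Iyengar, \emph{Class and rank of differential modules}, Invent. Math. 169 (2007), 1--35.

\bibitem[BH]{BH} W. Bruns and J. Herzog, \emph{Cohen-Macaulay rings}, Cambridge Stud. Adv. Math. 39, Cambridge Univ. Press, 1993.

\bibitem[Ca]{Ca} G. Carlsson, \emph{Free $(\ZZ/2)^k$-actions and a problem in commutative algebra}, Transformation groups, Pozna\'n 1985, Lecture Notes in Math. 1217, Springer, 1986, 79--83.

\bibitem[Ha]{Ha} S. Halperin, \emph{Rational homotopy and torus actions}, Aspects of topology, London Math. Soc. Lecture Note Ser. 93, Cambridge Univ. Press, 1985, 293--306.

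\bibitem[Ho]{Ho} G. Horrocks, \emph{Vector bundles on the punctured spectrum of a local ring}, Proc. London Math. Soc. (3) 14 (1964), 689--713.

\bibitem[IW]{IW} S. Iyengar and M. Walker, \emph{Examples of finite free complexes of small rank and small homology}, Acta Math. 221 (2018), 143--158.

\bibitem[OSS]{OSS} C. Okonek, M. Schneider and H. Spindler, \emph{Vector bundles on complex projective spaces}, Progr. Math. 3, Birkh\"auser, 1980.

\bibitem[PV]{PV} A. Polishchuk and A. Vaintrob, \emph{Algebraic construction of Witten's top Chern class}, Contemp. Math. 276, Amer. Math. Soc., 2001, 229--249.

\bibitem[Pu]{Pu} V. Puppe, \emph{Multiplicative aspects of the Halperin-Carlsson conjecture}, Georgian Math. J. 16 (2009), 369--379.

\bibitem[Wa]{Wa} M. Walker, \emph{Total Betti numbers of modules of finite projective dimension}, Ann. of Math. (2) 186 (2017), 641--646.

\bibitem[Zo]{Zo} L. Zoller, \emph{New bounds on the toral rank with application to cohomologically symplectic spaces}, Transform. Groups 25 (2020), 625--644.

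\end{thebibliography}

\end{document}
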